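# Shrinking of pullbacks and the boundaries of Siegel disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary rational map, we prove that the pullbacks of a small neighbourhood of a repelling periodic point, or of any conical point, shrink to points. Nothing is assumed about the critical orbits. It follows that the boundary of a Siegel disk or Herman ring contains no repelling or parabolic periodic point, is nowhere dense in the Julia set, and carries no entropy. For a polynomial of any degree, the boundary of a Siegel disk contains no periodic point at all, whatever the rotation number.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and critical set $\mathrm{Crit}$. A *pullback* of order $n$ of a connected set $U$ is a component of $f^{-n}(U)$. Call $a\in J$ **shrinking** if it has a neighbourhood whose pullbacks of order $n$ have diameters tending uniformly to $0$. Let $\mathcal N$ be the set of non-shrinking points of $J$. It is closed and forward invariant.

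By Mañé's theorem [M], a point of $J$ is shrinking unless it is parabolic or lies in the limit set $\omega(c)$ of a recurrent critical point. This says nothing when a critical orbit is dense in $J$. It also leaves open whether the critical orbits responsible for a Siegel disk or a Cremer point can accumulate on repelling cycles.

Petersen and Roesch [PR] meet this difficulty in their work on the parabolic Mandelbrot set. Haïssinsky's surgery needs the critical orbit to avoid a repelling fixed point. On the main cardioid they deduce this from the a priori bounds of Dudko and Lyubich [DL]. We prove the underlying fact for all rational maps.

A point $a\in J$ is **conical** if there is $\delta_0>0$ such that, for infinitely many $k$, a branch of $f^{-k}$ sending $f^k(a)$ to $a$ is defined on $B(f^k(a),\delta_0)$. Repelling periodic points are conical.

**Theorem A.** *Let $f$ be any rational map of degree at least $2$.*

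1. *Every conical point is shrinking. So is every non-periodic iterated preimage of a repelling or parabolic periodic point.*
2. *The set $\mathcal N$ is the disjoint union of the set of parabolic periodic points and the set $\bigcup\omega(c)$, where $c$ runs over the recurrent critical points in $\mathcal N$.*

**Theorem B.**

1. *The boundary of a Siegel disk or Herman ring of a rational map contains no repelling or parabolic periodic point, and is nowhere dense in $J$. The return map has zero topological entropy on it.*
2. *The boundary of a Siegel disk of a polynomial contains no periodic point.*
3. *Every Cremer point, and every boundary point of a rotation domain, lies in the limit set of a recurrent critical point whose orbit accumulates on no repelling or parabolic periodic point.*

For example, if $z^d+c$ has an irrationally indifferent cycle, its critical orbit accumulates on no repelling periodic point. The case $d=2$ is the input used in [PR].

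**Previous results.** Douady and Sullivan conjectured that Siegel disks of rational maps are Jordan domains. Whether their boundaries can contain a periodic point, or be all of $J$, are long-standing weaker questions; see Rogers [R] for the topological alternatives.

- The conjecture holds for rotation numbers of bounded type (Zhang [Z1], after Douady, Ghys, Herman, Świątek, Zakeri and Shishikura). For polynomials it holds for almost every rotation number [PZ, Z2].
- Pérez-Marco's theory of hedgehogs [PM] treats disks near whose closure $f$ is univalent.
- Without such restrictions, the strongest results come from pseudo-Siegel bounds. Dudko and Lyubich [DL] show that the critical orbit of an irrationally neutral quadratic polynomial lies in a "Mother Hedgehog" on which the map is injective. Dudko, Luo and Zhang [DLZ] extend this to limits of polynomials having all critical points on the boundary of one bounded-type Siegel disk. They state the general polynomial case as a conjecture.

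To my knowledge, Theorem B was open even for cubic polynomials. We do not prove the Jordan curve conjecture. For rational maps that are not polynomials, we do not exclude a Cremer point on the boundary of a rotation domain.

**Method.** We first show that the pullbacks of $B(a,s/4)$ stay small unless some nearly periodic orbit of disks reaches the circle $\partial B(a,s)$ without going deeper (§3). We then show that, up to bounded error, there are boundedly many such orbits in each dyadic range of periods, and that their sizes are summable (§§4–8). So most radii $s$ are unobstructed.

The counting rests on the fact that $n$ steps of the critical orbits contain $O(n)$ points, so that their complement has hyperbolic area $O(n)$. This is the mechanism of Ye's recent proof of the no-wandering-domains theorem [Y]; see also [L]. Section 3 follows Mañé's scheme, with ideas from Rivera-Letelier's backward contraction [RL]. Section 6 uses an approximate Fatou coordinate and bounds distortion by sums of areas, as in [GS].

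## 2. Preliminaries

Distances, diameters and $|Df|$ are spherical. If $F(z)$ is near $z$, then $F'(z)$ is computed in a stereographic chart centred at $z$. The letter $C$ denotes large constants that may change from line to line, and $A\asymp B$ means $A/C\le B\le CA$. Constants may depend on $f$ and on parameters already fixed, but never on an orbit, an iterate or a scale.

A **pair** $(z,r)$ is a point and a radius. Two pairs are **$K$-close** if $1/K\le r/r'\le K$ and $|z-z'|\le Kr$. They **$\varepsilon$-match** if $1/2\le r/r'\le2$ and $|z-z'|\le\varepsilon\min(r,r')$. A family of pairs has **multiplicity** at most $M$ if each member is $2$-close to at most $M$ members. By the pigeonhole principle, sufficiently many pairs $K$-close to a given one include any prescribed number that pairwise $\varepsilon$-match.

We say that $f^T$ is **$M$-regular** on $B(z,r)$, or that $(z,r,T)$ is an **$M$-regular segment**, if $f^T$ is at most $M$-to-one there and $\operatorname{diam}f^j(B(z,r))\le1$ for $j\le T$. *Regular* means $1$-regular. The **pairs of the segment** are $(f^j(z),r_j)$, where $r_j=\operatorname{diam}f^j(B(z,r/2))$. We freely replace $r_j$ by a comparable number, such as $r|Df^j(z)|$ when $M=1$.

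We use the following standard facts.

**(D1)** The $M$-valent functions on a disk form a compact family modulo affine maps of the range [H]. So, for an $M$-regular segment, the following hold in $B(z,r/2)$.

- Only boundedly many $(\zeta,j)$ with $j\le T$ satisfy $f^j(\zeta)\in\mathrm{Crit}$.
- The image under $f^j$ of a disk of radius $\asymp r$ contains a disk of radius $\asymp r_j$ about the image of its centre.
- The map $f^j$ is univalent on a disk of radius $\asymp r$ about any point at distance at least $r/C$ from its critical points.

**(D2)** Let $W$ be simply connected, of diameter at most $1$, and let $\phi:W\to B(\phi(z),r)$ be proper of degree at most $M$. Let $W(\lambda)\ni z$ be the pullback of $B(\phi(z),\lambda r)$. Fix $\lambda_0<1$. For $\lambda\le\lambda_0$,
$$\operatorname{diam}W(\lambda)\le C\lambda^{1/M}\operatorname{diam}W(\lambda_0),\qquad W(\lambda)\supset B(z,\operatorname{diam}W(\lambda)/C).$$
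Pullbacks in $W(\lambda_0)$ of disks of radius $\asymp r$ have diameter $\asymp\operatorname{diam}W(\lambda_0)$. See [CJY].

**(D3)** Inverse branches on a small disk omit one of two fixed periodic orbits of length at least $3$, so they form a normal family. With Koebe's theorem, this gives the following. If the branch $f^T(z)\mapsto z$ is defined on $B(f^T(z),R)$, then $f^T$ is regular on $B(z,R/(C|Df^T(z)|))$. The converse holds up to constants.

**(D4)** The forward images of a disk of given radius centred in $J$ have diameters bounded below. After a bounded time, all these diameters exceed $1$.

**(D5)** (Shrinking Lemma [LM].) Let $U'\Subset U$ be disks centred in $J$. The pullbacks of $U'$ lying in pullbacks of $U$ of bounded degree have diameters tending uniformly to $0$ with their order.

**Lemma 2.1.** *Given $m_0$, $L$ and $\varepsilon>0$, there is $L'$ with the following property. Let $R=|f^j(z)-x|\le\pi/L'$. Suppose that $A=\{R/L'<|\zeta-x|<L'R\}$ contains no critical value of $f^j$, and that its pullback through $z$ has degree $m\le m_0$. Then there is $x_0\in f^{-j}(x)$ such that $f^j$ is $\varepsilon$-close to $\zeta^m$ on $\{|\zeta|\le L\}$, in rescaled charts placing $x_0,x$ at $0$ and $z,f^j(z)$ at $1$.*

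*Proof.* The successive pullbacks of the circle $|\zeta-x|=\sqrt{L'}R$ have collars of large modulus on both sides. So they bound small disks, and $f$ maps each of these disks properly onto the next. Thus $f^j$ is a proper map of degree $m$ between disks, with all critical values very near the centre. Uniformize the domain and apply Koebe's theorem. ∎

In this situation, $m$ is the product of the local degrees of $f$ at the critical points enclosed by the successive pullbacks.

## 3. Reduction to cycles

Fix $a\in J$ that is not a parabolic periodic point, and a small scale $\ell>0$. Critical orbits in the Fatou set stay away from $a$. So every critical point whose orbit comes within $C\ell$ of $a$ lies in $J$.

**Lemma 3.1.** *Fix $M$, $\lambda<1$ and $\varepsilon>0$, and let $\ell$ be small. If a pullback $W$ of $B(z,r)\subset B(a,2\ell)$ has degree at most $M$, then the pullbacks of $B(z,\lambda r)$ in $W$ are simply connected and have diameter less than $\varepsilon$.*

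*Proof.* If this failed for $M=1$, normality would give a disk on which a sequence of iterates converges to the constant $a$. By (D4) the disk lies in the Fatou set. By Sullivan's theorem [S] and the classification of Fatou components, $a$ would be parabolic.

In general, choose a circle about $z$, of radius between $\lambda r$ and $r$, at distance at least $r/C$ from $\partial B(z,r)$ and from the boundedly many critical values. By the case $M=1$ and Koebe's theorem, its preimage in $W$ has small length, and likewise at all intermediate orders. A component of the preimage under $f$ of a small topological disk is a disk of diameter less than $1$, and is therefore small if its boundary is short. Induction on the order finishes the proof. ∎

We need two kinds of nearly periodic orbits.

A **univalent $K$-cycle** of period $p$ is an orbit $z_0,\dots,z_{4p}$ in $J$ and a number $\rho>0$ such that:

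- the branch $z_{4p}\mapsto z_0$ is defined on $B(z_{4p},\rho)$;
- with $\rho_k=\rho/|Df^{4p-k}(z_k)|$, the pairs $(z_k,\rho_k)$ and $(z_{k+p},\rho_{k+p})$ are $K$-close for $k\le3p$.

A **critical $K$-cycle** of period $p$ consists of $c\in\mathrm{Crit}\cap J$ and two $K$-regular segments $(c,\sigma,p)$ and $(\zeta,\sigma,p)$ such that:

- $f^p(\zeta)=c$, and the $k$-th pairs of the two segments are $K$-close for each $k$;
- the pairs $(z_k,\rho_k)$ of the first segment have $(z_0,\rho_0)$ and $(z_p,\rho_p)$ $K$-close.

For a critical cycle,
$$|f^p(c)-c|\asymp\sigma. \tag{3.1}$$
Indeed, $f^p$ is critical at $c$, so otherwise it would map a disk about $c\in J$ into itself.

A cycle **obstructs** $s\in(\ell,2\ell)$, with **size** $\rho_i$, if
$$|z_k-a|\ge s-K\rho_k\ \text{ for all }k,\qquad |z_i-a|\le s+K\rho_i. \tag{3.2}$$
Here $i=4p$ for a univalent cycle, and $i$ is some index less than $p$ for a critical cycle.

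**Proposition 3.2.** *There is $K\ge4$ with the following property. Let $\varepsilon>0$ and let $\ell$ be small. If some $s\in(\ell,2\ell)$ is obstructed by no $K$-cycle of size at most $K\ell$, then all pullbacks of $B(a,\ell/4)$ have diameter less than $\varepsilon$.*

*Proof.* Put $D=B(a,s)$ and $\delta(z)=s-|z-a|$. A *chain* is a backward orbit $z^0\in D,z^1,\dots,z^k$, with $f(z^{j+1})=z^j$. Let $W_j(\lambda)\ni z^j$ be the pullback of $B(z^0,\lambda\delta(z^0))$. A *hit* of $W(\lambda)$ is an index $j\ge1$ such that $W_j(\lambda)$ meets $\mathrm{Crit}$. For a small constant $\alpha$, a *reset* is an index $i\ge1$ with
$$z^i\in D,\qquad \operatorname{diam}W_i(1/4)\le\alpha\,\delta(z^i).$$
Put $N=2d-1$ and $M=d^N$.

**Claim.** If $k$ is the $N$-th hit of $W(1/2)$, there is a reset $i\le k$.

The claim implies the proposition. Replace a chain by the chain starting at a reset, for as long as possible. The sets $W(1/4)$ only increase. The final chain has fewer than $N$ hits of $W(1/2)$, so Lemma 3.1 applies to it.

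Suppose that $W$ is a counterexample to the claim with $k$ minimal. By Lemma 3.1 we may apply (D2) to all chains with boundedly many hits.

*Step 1.* Let $W'$ be a chain of length $k$ such that $W'(1/4)$ has more than $2N$ hits. We show that, for some $1\le i\le k$,
$$\operatorname{diam}W'_i(1/4)\le C\alpha^{1+1/M}\delta(z'^{\,i}). \tag{3.3}$$
By minimality, $W'$ has a reset $i_1$ no later than the $N$-th hit of $W'(1/4)$. The chain $W''$ starting there satisfies $W'_{i_1+j}(1/4)\subset W''_j(\alpha)$. So $W''(1/2)$ has at least $N$ hits, and there is a reset $i_2$ no later than the $N$-th. Now (D2) gives (3.3) with $i=i_1+i_2$.

*Step 2.* For $\zeta\in W_k(1/2)$, let $W^\zeta$ be the chain of length $k$ ending at $\zeta$. The map $f^k$ has degree at most $M$ on $W_k(1/2)$, so this set is covered by boundedly many sets $W^\zeta_k(1/100)$. Hence any $\zeta$ is joined to $z^k$ by a sequence of boundedly many points, consecutive ones having intersecting sets $W^{\bullet}_k(1/100)$.

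We show by induction along this sequence that $W^\zeta(1/4)$ has at most $2N$ hits. If this holds for the earlier points, then (D2) gives, for every $j$,
$$\operatorname{diam}W_j(1/4)+|z^j-\zeta^j|\le C\operatorname{diam}W^\zeta_j(1/100).$$
If $W^\zeta(1/4)$ had more than $2N$ hits, (3.3) would then give a reset of $W$, provided $\alpha$ is small. This completes the induction.

Write $W_j=W_j(1/2)$ and $\sigma_j=\operatorname{diam}W_j$. By (D2), $\operatorname{diam}W^\zeta_j(1/8)\asymp\sigma_j$ for all $\zeta$. Therefore, for every $y\in W_j$, the segment $(y,\sigma_j/C,j)$ is $C$-regular, and its $i$-th pair has radius $\asymp\sigma_{j-i}$. Since there is no reset, also
$$\delta(y)\le C\sigma_j\qquad(y\in W_j). \tag{3.4}$$

*Step 3.* There are at most $2d-2$ critical points. So some $c$ lies in both $W_m$ and $W_{m+p}$, where $1\le m<m+p\le k$.

The set $W_p$ meets $W_0$ at $f^m(c)$, so $\sigma_p\ge\sigma_0/C$ by (3.4). Comparing the two segments centred at $c$ gives $\sigma_{m+p}\ge\sigma_m/C$. Conversely $\sigma_m\ge\sigma_{m+p}/C$, since otherwise $f^p$ maps a disk about $c\in J$ into itself. Thus, for $0\le j\le m$, the sets $W_j$ and $W_{j+p}$ both contain $f^{m-j}(c)$ and have comparable diameters.

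If $m\le4(2N+1)p$, choose $\zeta\in W_{m+p}$ with $f^p(\zeta)=c$. This gives a critical cycle, and (3.2) holds with $i\equiv m \pmod p$.

If $m>4(2N+1)p$, consider the chain $f^m(c),\dots,c$. At level $1/4$ it has at most $2N$ hits, so one of its first $2N+1$ blocks of length $4p$ has none. This block is a univalent cycle satisfying (3.2).

In both cases the size is $\asymp\sigma_0\le C\ell$. For large $K$ this contradicts the hypothesis. ∎

## 4. Marked pairs

Let $S$ consist of $\mathrm{Crit}$, a fixed periodic orbit of length at least $3$, the point $a$, and a point $a'$ at distance $\ell$ from $a$. For $n\ge1$ put
$$P_n=\bigcup_{j=0}^nf^j(S),\qquad\text{so that } |P_n|\le Cn.$$
For $x\in P_n$ and $r>0$ define the **depth**
$$\operatorname{dep}_n(x,r)=1+\min_{x'\in P_n\setminus\{x\}}\bigl|\log(|x-x'|/r)\bigr|.$$
For $t\ge1$, a pair $(z,r)$ is **$(K,t)$-marked at time $n$** if some $x\in P_n$ has $|z-x|\le Kr$ and $\operatorname{dep}_n(x,r)\le Kt$. In this section $K$ is arbitrary, and constants may depend on it.

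Let $h_n$ be the hyperbolic density of $\widehat{\mathbb C}\setminus P_n$. Its total area is at most $Cn$, by Gauss–Bonnet. By the Schwarz lemma, $h_{n+j}(f^j\zeta)|Df^j(\zeta)|\ge h_n(\zeta)$. Comparison with a thrice-punctured sphere and with an annulus [BP] gives
$$h_n(\zeta)\ge\frac1{Cr\operatorname{dep}_n(x,r)}\quad\text{if }|\zeta-x|\le Kr, \tag{4.1}$$
$$h_n(\zeta)\le\frac C{r\operatorname{dep}_n(x,r)}\quad\text{if }|\zeta-x|=r\text{ and }\operatorname{dep}_n(x,r)\ge2. \tag{4.2}$$

**Lemma 4.1.** *A family of bounded multiplicity, all of whose pairs are $(K,t)$-marked at time $n$, has at most $Ctn$ members.*

*Proof.* Choose increasing maximal $e^{-j}$-separated sets $N_j\subset P_n$, $j\in\mathbb Z$, and put $u=\lceil Kt\rceil+5$. A marked pair with $e^{-j-1}<r\le e^{-j}$ lies within $Cr$ of a point of $N_{j+u}$ that has a *partner*: another point of $N_{j+u}$ at distance less than $e^{u-j}/2$.

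Partners of points of $N_{j-u}$ lie outside $N_{j-u}$, and distinct points of $N_{j-u}$ have distinct partners. So at most $2(|N_{j+u}|-|N_{j-u}|)$ points have partners. Each accounts for boundedly many pairs of this scale. The sum over $j$ telescopes to at most $Cu|P_n|$. ∎

**Lemma 4.2.** *If the initial pair of a $K$-regular segment $(z,r,T)$ is $(K,t)$-marked at time $n$, then its $j$-th pair is $(C,t)$-marked at time $n+j$.*

*Proof.* Let $x$ be the marking point. Choose a subdisk of radius $\asymp r$ on which $f^j$ is univalent. There is $\tilde x\in P_{n+j}$ within $Cr_j$ of $f^j(z)$. Otherwise the inverse branch would extend to a large disk free of $P_{n+j}$, and its image would contain $x$, by (D3).

By (4.1) and the Schwarz lemma, $h_{n+j}\ge1/(Ctr_j)$ on a disk of radius $\asymp r_j$ in the image of the subdisk. Apply (4.2) at a point of this disk whose distance from $\tilde x$ is $\asymp r_j$. ∎

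**Lemma 4.3 (merging).** *Fix $K,M,\varepsilon$. Consider $K$-regular segments of length at least $m$ whose initial pairs are $(K,t)$-marked at a time at most $Km$. Suppose that the first $m$ pairs of each segment have multiplicity at most $K$. If there are more than $Ct$ segments, then some $M$ of them have pairs, among their first $m$, that pairwise $\varepsilon$-match.*

*Proof.* Otherwise the first $m$ pairs of all the segments together have bounded multiplicity. By Lemmas 4.2 and 4.1 there are at most $Ctm$ of these pairs. ∎

**Lemma 4.4.** *Let $z\in J$ and $F=f^q$, with $1/K\le|DF(z)|\le K$. Let $R$ be the radius of the largest disk about $F(z)$ on which the branch $F(z)\mapsto z$ is defined. Suppose $|F(z)-z|\le KR$. Then there is $x\in P_q$ with $|F(z)-x|=R$ and $\operatorname{dep}_{2q}(x,R)\le C$.*

*Proof.* Let $x$ be a singular point of the branch on the boundary circle, and suppose its depth is large. Then $R$ is small, and a long annulus about $x$ through $F(z)$ is free of $P_{2q}$. Its pullback through $z$ omits $P_q$, hence omits $x$. Let $m$ be the degree of this pullback.

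In the coordinate $\log(\zeta-x)$, the inverse branch is univalent on a disk whose radius is large if $m$ is large. Its derivative at the centre is $\asymp R$. Since its image omits $x$, Koebe's theorem bounds $m$.

So Lemma 2.1 applies. Because the pullback omits $x$, its centre satisfies $|x_0-x|\ll R$. If $m=1$, the branch extends across $x$, a contradiction. If $m\ge2$, then $F$ maps $B(x,R/C)$ compactly into itself. This gives an attracting periodic point within $CR$ of $J$. There are only finitely many attracting periodic points, so this is impossible for small $R$. ∎

## 5. A summable weight on times

From now on $K$ is the constant of Proposition 3.2. We choose further constants in the order $\tau,\mu,\varepsilon_0,\varepsilon_1$, each small in terms of those before it, and then a large $K'$. The constant $\mu$ may depend on $a$. None of them depends on $\ell$. The letter $t$ now denotes a power of $2$.

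A **$t$-seed** is a triple $(y,x,n)$ with $y\in J$, $x\in P_n$, $r=|y-x|>0$ and $\operatorname{dep}_n(x,r)\le t$. Its pairs are $(y_j,r_j)=(f^j(y),r|Df^j(y)|)$. Its **life** is the least $T\ge1$ at which one of the following occurs:

- **(E1)** $f^T$ is not regular on $B(y,\varepsilon_0r)$;
- **(E2)** for some $i<T$, we have $|y_T-y_i|\le\varepsilon_1r_i$ and $|(f^{T-i})'(y_i)-1|\le\varepsilon_1$.

The life is finite by (D4). The pairs with $j<T$ have bounded multiplicity, since (E2) has not occurred. Call the pairs with $j<T/2$ *early*.

For each $t$ we choose **representatives** among the $t$-seeds. For $n=1,2,\dots$ in turn, add a maximal set of seeds with third entry $n$, subject to the rule that early pairs of different representatives never $\varepsilon_1$-match. Then every $t$-seed $(y,x,n)$ has an early pair that $\varepsilon_1$-matches an early pair of a representative whose third entry is at most $n$.

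Call $(n,T)$ a **$t$-link** in any of three cases.

- **(I)** Some representative $t$-seed with third entry $n$ has life $T$.
- **(II)** Some $K'$-regular segment $(z,r,T)$ with $f^T(z)\in\mathrm{Crit}$ has its initial pair $(K',t)$-marked at time $n$.
- **(III)** Some univalent $K'$-cycle of period $T$ has a pair with $k<T$ that is $(K',t)$-marked at time $n$, and its pairs with $k\le3T$ have multiplicity at most $K'$.

Write $\lg n=\lceil\log_2n\rceil$.

**Lemma 5.1.** *For each $\nu$, the $t$-links with $\lg n\le\nu<\lg T$ have at most $Ct$ different values of $\lg T$.*

*Proof.* Put $m=2^\nu$. It suffices to bound a family of links of one type whose lengths $T$ are at least $2m$ and differ pairwise by more than $m$. We apply Lemma 4.3.

For type I, no two of the segments have matching early pairs.

For type II, suppose that many pairs match closely, and that the remaining times until the critical point are all different. The disk with the longest remaining time then contains precritical points of many different orders, contrary to (D1). This bounds both the multiplicity within one segment and the number of segments with matching pairs.

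For type III, suppose that many cycles, of different periods $T_i$, have closely matching pairs at indices less than $2T_i$. The cycle with the longest period follows the $i$-th cycle for $T_i$ further steps. So after $T_i$ steps its pair is $C$-close to its pair at the matching time. As this holds for each $i$, it contradicts the bound on multiplicity. ∎

**Lemma 5.2.** *There is a function $V(n)>0$, depending only on $\lg n$, with $V(1)=1$ and the following properties.*

- **(V1)** $\sum_\nu V(2^\nu)\le C$.
- **(V2)** $V(n')\ge\frac n{2n'}V(n)$ *for* $n'\ge n$.
- **(V3)** *If $(n',T)$ is a $t$-link and $n'\le n$, then* $V(\max(n,T))\ge V(n)/(2t^2)$.

*Proof.* To each $t$-link attach the integer interval $[\lg n,\lg T)$, with weight $1/(2t^2)$. For each $t$ and each right endpoint, keep only the longest interval. Add all intervals $[\nu,\nu+1)$, with weight $1/2$. By Lemma 5.1, the intervals containing any given integer have bounded total weight.

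Let $V(2^\nu)$ be the largest product of weights of a finite family of intervals whose union is $[0,\nu)$. Then (V2) and (V3) are immediate.

For (V1), select each interval independently, with probability equal to its weight. The probability that $\nu$ is the least uncovered nonnegative integer is at least
$$V(2^\nu)\prod_{I\ni\nu}(1-\text{weight}(I))\ge V(2^\nu)/C.$$
These events are disjoint. ∎

## 6. Two estimates along orbits

The next two lemmas deal with the events (E1) and (E2). In each case we look for a point of some $P_n$ that is much closer to the orbit and has controlled depth. We write $z_i=f^i(z_0)$.

### Loss of univalence

**Lemma 6.1.** *Let $z_0\in J$, $x\in P_n$ and $r_i=|z_0-x|\,|Df^i(z_0)|$. Let $R_i$ be the radius of the largest disk about $z_i$ on which the branch $z_i\mapsto z_0$ is defined. Suppose $j\ge1$, $r_j>0$ and $R_j\le\varepsilon r_j$, with $\varepsilon$ small.*

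*Then there are $j'\in[j,\infty]$ and points $x_i\in P_{n+i}$, for $j\le i\le j'$, such that $e_i=|z_i-x_i|$ and $\gamma_i=r_i/e_i$ satisfy*
$$\gamma_i\ge\frac1{C\varepsilon},\qquad i\le Cj\log\gamma_i,\qquad R_i\le Ce_i.$$
*If $j'<\infty$, then $\operatorname{dep}_{n+j'}(x_{j'},e_{j'})\le C\log\gamma_{j'}$. The constants depend only on $f$.*

*Proof.* Let $x_*$ be a singular point of the branch on $\partial B(z_j,R_j)$. Put $\gamma=r_j/R_j$ and $u=\operatorname{dep}_{n+j}(x_*,R_j)-1$. If $u\le C\log\gamma$, take $j'=j$ and $x_j=x_*$.

Otherwise, pull back the annulus $\{e^{-u}R_j<|\zeta-x_*|<e^uR_j\}$ along the orbit. Suppose no critical point is enclosed twice. Then the degree is at most $d^{2d-2}$, and Lemma 2.1 applies down to time $0$. The pullback of the outer half of the annulus surrounds a disk of diameter $\asymp r_0/\gamma$ at $z_0$. It separates this disk from $x$ and from a distant point of $S$. Its modulus is therefore at most $C\log\gamma$, so $u\le C\log\gamma$, which we excluded.

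So, going backwards, there is a first moment $i_1$ at which some critical point $c$ is enclosed for the second time. Let $i_1+p<j$ be the other time. The degree from $i_1$ to $j$ is bounded. Put $x_i=f^{i-i_1}(c)$ for $i\ge i_1$.

Fix a large $L$. Call $i$ *deep* if no point of $P_{n+i}$ has distance from $x_i$ in $[e_i/L,Le_i]$. By Lemma 2.1, all $i\in[i_1,j]$ are deep, and $\gamma_j\asymp\gamma$. Let $j'$ be the first later time that is not deep. The depth at $j'$ is bounded.

Call a deep time $i$ a *passage* if the hole $H_i=B(x_i,e_i/L)$ contains a critical point. At a deep time, $f$ is close to a power map on $B(x_i,10e_i)$, in rescaled charts centred at $x_i$ and $x_{i+1}$. The exponent is at least $2$ at a passage and is $1$ otherwise. By Lemma 2.1 and backward induction, the same description holds for the iterate between any two times in $[i_1,j')$ with at most one passage between them. Hence
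$$R_i\le Ce_i,\qquad \gamma_i\ge C^{-1}(3/2)^{\#\{\text{passages in }[j,i)\}}\,\gamma_j\qquad(j\le i\le j').$$

Since $p\le j$, it remains to show that each interval $[i,i+p)$, with $i\ge i_1$ and $i+p<j'$, contains a passage. Take the least $i$ for which this fails. Then $i>i_1+p$, and $i-1$ is a passage.

The map $f$ sends points of $P_{n+k}$ in $H_k$ into $H_{k+1}$ as long as the times are deep. Since $c\in H_{i_1+p}$, we get $x_{i-p}\in H_i$. Now $f^p$ is nearly affine on $B(x_i,10e_i)$ and sends $x_{i-p}$ to $x_i$. It cannot map $B(x_i,2e_i)$ into itself, because $z_i\in J$. So its inverse branch $x_i\mapsto x_{i-p}$ is defined on $B(x_i,e_i)$. The first step of that branch sends $x_i$ to $x_{i-1}$. This is impossible, because $i-1$ is a passage. ∎

### Returns close to the identity

Let $z_0\in J$ and $F=f^q$. Put $w_k=|F(z_k)-z_k|$. In this subsection, $R_k$ is the radius of the largest disk about $F(z_k)$ on which the branch $F(z_k)\mapsto z_k$ is defined. Call $(z_0,q)$ a **slow return** if
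$$w_0\le R_0/2\qquad\text{and}\qquad|F'(z_0)-1|\le\mu.$$
Its **exit time** $E\in[0,\infty]$ is the least $k$ with $w_k>\mu^3R_k$.

**Lemma 6.2.** *Let $(z_0,q)$ be a slow return with $w_0>0$. For $k\le E$ we have $|F'(z_k)-1|\le2\mu$ and $w_k\le R_k/2$. For $k<E$, the map $F^5$ is regular on $B(z_k,R_k/C)$.*

*If $E<\infty$, there is $x\in P_{2q}$ with $|z_E-x|\asymp R_E$ and $\operatorname{dep}_{2q}(x,R_E)\le C$. Moreover, one of the following holds.*

1. $w_E\asymp w_0|Df^E(z_0)|$.
2. *There is $Q\le E/10$ such that $(2q,Q)$ is a $1$-link, $(z_0,Q)$ is a slow return, and $|z_Q-z_0|\le10\tau w_0$.*

*Proof.* Constants in this proof do not depend on $\mu$. The point $x$ comes from Lemma 4.4, once the first assertions are proved. If $E=0$, there is nothing else to prove. Assume $E>0$.

*Step 1: local estimates.* Suppose $w_k\le C\mu^3R_k$ and $|F'(z_k)-1|\le3\mu$. By (D3), $F^5$ is regular on $B(z_k,R_k/C)$. For $i\le q$, the map $f^i$ conjugates $F$ near $z_k$ to $F$ near $z_{k+i}$ with bounded distortion. So
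$$w_{k+i}/R_{k+i}\le Cw_k/R_k,\qquad F'(z_{k+i})=F'(z_k)+O(\mu^3).$$
Also $w_{k+q}\asymp w_k$ and $R_{k+q}\asymp R_k$. Hence the ratios $w_j/R_j$ are comparable for $k\le j\le k+q$.

If $k<E$ and $\mu\le|F'(z_k)-1|\le2\mu$, then $F-\mathrm{id}$ is injective on $B(z_k,\mu R_k/C)$. It has a zero within $C\mu^2R_k$ of $z_k$, a fixed point of $F$ with multiplier $F'(z_k)+O(\mu^2)$. The map $f$ sends this fixed point to the one near $z_{k+1}$ and preserves its multiplier. So $F'(z_k)$ varies by only $O(\mu^2)$ during any run of such times. Therefore $|F'(z_k)-1|\le2\mu$ and $w_k\le C\mu^3R_k$ for all $k\le E$.

*Step 2: an almost invariant form.* With $(b_1,\dots,b_4)=(1,-3,3,-1)$, put
$$\Omega=4\sum_{j=1}^4\frac{b_j\,d\zeta}{F^j(\zeta)-\zeta}.$$
Since $\sum b_j=0$, this form is independent of the Möbius chart. Since $\sum b_j/j=1/4$,
$$\Omega=(1+O(\mu))\frac{d\zeta}{F(z_k)-z_k}\qquad\text{on }B(z_k,100w_k).$$
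The relative error is below $1/2$ on $B(z_k,w_k/(C\mu))$. So the coefficient of $\Omega$ has logarithmic derivative $O(\mu/w_k)$ on $B(z_k,100w_k)$.

Let $\phi$ be an iterate of $f$ that is regular on $B(z_k,R)$, where $R\ge R_k/C$. We claim that
$$\phi^*\Omega=\bigl(1+O(\mu^2w_k^2/R^2)\bigr)\,\Omega\qquad\text{on }B(z_k,100w_k). \tag{6.1}$$
Since $\phi$ commutes with $F$, we have $\phi^*\Omega-\Omega=4\sum b_j\Psi(u_j)\,d\zeta$, where
$$u_j=F^j(\zeta),\qquad\Psi(u)=\frac{\phi'(\zeta)}{\phi(u)-\phi(\zeta)}-\frac1{u-\zeta}.$$
By Koebe's theorem, $\Psi$ is holomorphic with $|\Psi^{(i)}|\le C/R^{i+1}$ for $i\le3$. The sums $\sum b_j(u_j-u_1)^i$ for $i=0,1,2$ are respectively $0$, $O(\mu^2w_k)$ and $O(\mu w_k^2)$. Taylor's formula gives $\sum b_j\Psi(u_j)=O(\mu^2w_k/R^2)$, which proves (6.1).

*Step 3: few close returns.* Call $k<k'$ in $[0,E]$ *twins* if $|z_k-z_{k'}|\le\tau w_k$. The disks $B_k=B(z_k,\tau w_k/10)$ of two times that are not twins are disjoint. By Lemma 4.4 and (4.1), $B_k$ has $h_{2q}$-area at least $(w_k/R_k)^2/C$.

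Let $Q$ be the least difference between twins. If there are no twins, or if $Q>E/10$, the disks $B_k$ have bounded overlap. Then $\sum_{k\le E}(w_k/R_k)^2\le Cq$. Split $[0,E]$ into blocks of length $q$ and one shorter block. By Step 1, the errors in (6.1) over these blocks add up to $O(\mu^2)$. This gives alternative 1.

*Step 4: a close return persists.* Suppose $Q\le E/10$, and let $k^*,k^*+Q$ be twins. Let $I\subset[0,E-Q]$ be the largest interval containing $k^*$ on which $|z_{k+Q}-z_k|\le10\tau w_k$. We show that $I=[0,E-Q]$.

Put $q_*=\min(q,Q)$. Define $R^*_j$ like $R_j$, but for $f^{q_*}$, and put $\vartheta_j=w_j/R_j^*$. For $k\in I$ and $k\le j\le k+Q$, the numbers $\vartheta_j$ are comparable over $q_*$ consecutive times, and $B_j$ has $h_{2q_*}$-area at least $\vartheta_j^2/C$.

For $q_*=q$ this was shown above. For $q_*=Q<q$, Step 1 shows that $f^Q$ moves $z_j$ by at most $w_j$ and is nearly affine on $B(z_j,100w_j)$. It commutes with $F$, so its derivative is near $1$. Thus Lemma 4.4 and the comparison of ratios in Step 1 apply to $f^Q$.

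For $k\in I$ put
$$U_k=\bigcup_{j=k}^{k+Q-1}B_j,\qquad \mathcal E_k=\frac{\mu^2}{q_*}\sum_{j=k}^{k+Q-1}\vartheta_j^2.$$
The union is disjoint, by the choice of $Q$. So for any set of indices whose $U_k$ are pairwise disjoint, the area bound gives
$$\sum\mathcal E_k\le C\mu^2. \tag{6.2}$$

Apply (6.1) over blocks of length $q_*$. By induction on the blocks, for $i\le Q$ the map $f^i$ sends $B(z_k,10w_k)$ univalently into $B(z_{k+i},20w_{k+i})$ and preserves $\Omega$ up to a factor $1+O(\mathcal E_k)$. In particular $z_{j+Q}$ is within $C\tau w_j$ of $z_j$ for $k\le j\le k+Q$. The orbit thus nearly repeats. So the same estimates, with error $O(\mathcal E_k)$, hold between any two times in $[k,k+5Q]$.

Define
$$\xi(\zeta)=\int_\zeta^{f^Q(\zeta)}\Omega$$
along the short geodesic. Then $|\xi(z_k)|=(1+O(\mu))|z_{k+Q}-z_k|/w_k$. By the estimates just proved, $\xi$ differs from $\xi(z_k)$ by at most $C\mathcal E_k$, both on $U_k$ and at $z_{k+1}$.

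Suppose $I\ne[0,E-Q]$. Then $|\xi|\ge9\tau$ at an endpoint of $I$, because one step changes $|z_{k+Q}-z_k|/w_k$ by a factor $1+O(\mu)$. For a backward step this needs a remark. The points $z_{k-1}$ and $z_{k+Q-1}$ are near the $f^{q-1}$-images of $z_k$ and $z_{k+Q}$. So they are within $3w_{k-1}$ of each other, in a disk where $f$ is nearly affine.

Since $|\xi(z_{k^*})|\le2\tau$, the intervals with centre $|\xi(z_k)|$ and radius $C\mathcal E_k$, for $k\in I$, cover $[2\tau,9\tau]$. Choose a disjoint subfamily of total length at least $\tau$. The corresponding sets $U_k$ are disjoint, so (6.2) gives $\tau\le C\mu^2$. This is false for small $\mu$. Hence $I=[0,E-Q]$.

*Step 5.* We now have $|z_Q-z_0|\le10\tau w_0$, and $f^Q$ is regular on $B(z_0,10w_0)$. The near invariance of $\Omega$ gives
$$|(f^Q)'(z_0)-1|\le C_0\tau\mu+C\mu^2,$$
with $C_0$ independent of $\tau$. So $(z_0,Q)$ is a slow return.

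The orbit from time $E-4Q$ to time $E$, with $\rho=w_E$, is a univalent $2$-cycle of bounded multiplicity. Since $2w_E\le R_E<w_E/\mu^3$, the point $x$ shows that its initial pair is $(K',1)$-marked at time $2q$. So $(2q,Q)$ is a $1$-link of type III. ∎

## 7. The sizes of cycles are summable

Fix a small $\kappa>0$, depending only on the constants in (D3). Call a univalent cycle **reduced** if:

- **(R1)** $\rho$ is the largest radius on which the branch $z_{4p}\mapsto z_0$ is defined;
- **(R2)** for $k\le3p$ and $1\le q\le p/10$, the pairs with indices $k$ and $k+q$ do not $\kappa$-match;
- **(R3)** for $k\le3p$ and $q\le p/10$, any slow return $(z_k,q)$ has exit time at most $4p-k$.

By (R2), the pairs with $k\le3p$ have bounded multiplicity. By (R1),
$$f^p\text{ is not regular on }B(z_{ip},C\rho)\qquad(0\le i\le3). \tag{7.1}$$
Otherwise its inverse would be nearly affine on a large disk containing all the points $z_{ip}$. The fourth iterate of that inverse would extend the branch in (R1).

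**Proposition 7.1.** *Suppose that a $K$-cycle of period $p$, either critical or reduced univalent, obstructs some $s$ with size $\eta\ell\le K\ell$. Then $V(n)\ge\sqrt\eta/C$ for some $n\asymp p$.*

*Proof.* **The reference orbit.** We choose an orbit $z_0,\dots,z_{T_0}$ in $J$, with radii $\rho_k=\rho_0|Df^k(z_0)|$, such that
$$|z_0-a|\le C\ell,\qquad\rho_0\asymp\eta\ell,\qquad f^{T_0}\text{ is regular on }B(z_0,\rho_0/C).$$
For a univalent cycle, take the cycle itself, with $T_0=4p$.

For a critical cycle, let $i$ be the index in (3.2). By (D1), a disk of radius $\eta\ell/C$ about $f^i(\zeta)$ contains boundedly many points that meet $\mathrm{Crit}$ within $p-i$ steps. Its centre is one of them. Choose a small $r\asymp\eta\ell$ so that none of them has distance from the centre in $[r/10,r]$. Among those at distance less than $r/10$, let $z_0$ meet $\mathrm{Crit}$ first, at time $T_0$.

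By (D1), $f^{T_0}$ is regular on a disk of radius $\rho_0\asymp r$ about $z_0$. The pairs $(z_k,\rho_k)$ are $C$-close to the pairs with index $i+k$ of the segment $(\zeta,\sigma,p)$. The orbit of the critical point $z_{T_0}$ passes through $B(c,\sigma/2)$ and then comes within $C\ell$ of $a$. So the reference orbit lies in $J$.

**States.** A *state* is a triple $(k,x,n)$ with $k\le T_0$ and $x\in P_n$. Put $\Lambda=|z_k-x|/\rho_k$, and let $t$ be the least power of $2$ with $t\ge\operatorname{dep}_n(x,|z_k-x|)$. For a large constant $C_1$, call the state *good* if
$$\Lambda\ge1/C_1\qquad\text{and}\qquad V(n)\ge t^4\sqrt{\eta\Lambda}/C_1.$$
There is a good state with $k=0$ and $n=1$: let $x$ be whichever of $a,a'$ is farther from $z_0$.

All the times $n$ produced below are at most $Cp$ and satisfy $V(n)\ge\sqrt\eta/C$. So we are done as soon as one exceeds $p/10$, and we assume this does not happen.

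Given a good state with $\Lambda\ge\varepsilon_0^{-2}$, we shall either finish the proof, or find a good state with $\Lambda$ at most half as large, or reach the following situation:
$$\text{some }(z_k,\rho_k)\text{ is }(C,t)\text{-marked at a time }n\le p,\quad\text{and }V(n)\ge t^4\sqrt\eta/C. \tag{7.2}$$
A good state with $\Lambda<\varepsilon_0^{-2}$ also gives (7.2). In the estimates that lead to a new good state, the constants $C$ are independent of $\varepsilon_0,\varepsilon_1,K'$ and $C_1$.

**Following a representative.** In the univalent case, first replace $k$ by its residue modulo $p$. This changes $\Lambda$ and $t$ by bounded factors.

The $t$-seed $(z_k,x,n)$ has an early pair that matches an early pair of a representative $(y,x',n')$, with $n'\le n$. Let $T$ be the life of the representative and $r=|y-x'|$. Pull our orbit back along the representative. We obtain a point $y'$ within $C\varepsilon_1r$ of $y$ whose orbit joins ours before time $T/2$. Let $k_1$ be the index on our orbit that corresponds to time $T$. After the orbits join, $r|Df^j(y')|$ is comparable to $\Lambda$ times the corresponding radius $\rho$.

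The map $f^{k_1-1-k}$ is regular on $B(z_k,\varepsilon_0\Lambda\rho_k/C)$, and $\varepsilon_0\Lambda\ge1/\varepsilon_0$. So $k_1\le2p$ in the univalent case, by (7.1), and $k_1\le T_0+1$ in the critical case. In particular $T\le4p$. By (V3), the time $n_1=\max(n,T)$ satisfies
$$V(n_1)\ge\sqrt{\eta\Lambda}/(CC_1). \tag{7.3}$$

**Case 1: the cycle is critical and $k_1=T_0+1$.** The branch $z_{T_0}\mapsto y'$ is defined on a disk of radius $\varepsilon_0\Lambda\rho_{T_0}/C\ge\rho_{T_0}$. Either it has a singularity within distance $C\Lambda\rho_{T_0}$, or it extends far enough for its image to contain $x'$. In both cases $P_{2n_1}$ has a point whose distance from $z_{T_0}$ lies between $\rho_{T_0}$ and $C\Lambda\rho_{T_0}$.

Since $z_{T_0}\in\mathrm{Crit}\subset P_1$, we get $\operatorname{dep}_{2n_1}(z_{T_0},\rho_{T_0})\le C\log\Lambda$. With (7.3), this gives (7.2).

**Case 2: (E1) occurs, and we are not in Case 1.** Then $Df^T(y')\ne0$. By (D3), Lemma 6.1 applies to $y'$ and $x'$, with $j=T$ and $\varepsilon=C\varepsilon_0$. As long as we remain on the reference orbit, the branch back to $y'$ is defined on a disk of radius $\rho/C$, where $\rho$ is the current radius. So $\gamma_i\le C\Lambda$ at those times.

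Suppose that $j'$ lies beyond the end of the reference orbit. This can happen only in the univalent case, because $\gamma_i>0$. Then $2p\le CT\log\Lambda$. By (V2) and (7.3), $V(p)\ge\sqrt\eta/C$, and we are done.

Otherwise put $\gamma=\gamma_{j'}\ge1/(C\varepsilon_0)$. The point $x_{j'}$ gives a state with
$$\Lambda_{\rm new}\asymp\Lambda/\gamma\ge1/C,\qquad t_{\rm new}\le C\log\gamma,\qquad n_{\rm new}=n_1+j'\le Cn_1\log\gamma.$$
For small $\varepsilon_0$ we have $\sqrt\gamma\ge C\log^5\gamma$. So the new state is good, by (V2) and (7.3).

**Case 3: (E2) occurs and (E1) does not.** Since $\varepsilon_1\ll\varepsilon_0\mu$, Koebe's theorem gives a slow return $(z_{k_1},q)$, with $q\le T$ and displacement $w\le C\varepsilon_1\Lambda\rho_{k_1}$.

Every slow return at $z_{k_1}$ with $q\le p/10$ satisfies
$$w\ge\rho_{k_1}/C\qquad\text{and}\qquad k_1+E\le T_0. \tag{7.4}$$
In the univalent case this is (R2) and (R3). In the critical case, $f^q$ is locally injective along the orbit up to the exit time, so $k_1+E+q\le T_0$. The point $z_{k_1+q}$ reaches $\mathrm{Crit}$ before $z_{k_1}$ does. So it lies outside the disk about $z_{k_1}$ on which $f^{T_0-k_1}$ is regular, and the bound on $w$ follows.

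By (7.3) and (V2), the time $n=2n_1$ satisfies
$$n\ge2q,\qquad V(n)\ge\frac1{CC_1}\sqrt{\frac{\eta\,w}{\varepsilon_1\rho_{k_1}}}. \tag{7.5}$$
If alternative 2 of Lemma 6.2 holds, replace $q$ by $Q$ and $n$ by $\max(n,2Q)$. By (V3) and (V2), $V(n)$ is divided by at most $8$. Meanwhile $w$ is divided by at least $1/(10\tau)\ge64$. So (7.5) persists with the same constant.

By (7.4), alternative 1 holds after finitely many replacements. Lemma 6.2 then gives a state at index $k_1+E$, with bounded $t$ and
$$1/C\le\Lambda_{\rm new}\le C\mu^{-3}w/\rho_{k_1}\le C\mu^{-3}\varepsilon_1\Lambda.$$
For small $\varepsilon_1$ this state is good by (7.5), and $\Lambda_{\rm new}\le\Lambda/2$.

**Conclusion.** After finitely many steps we reach (7.2).

In the univalent case, the pair whose index is the residue of $k$ modulo $p$ is also marked. So $(n,p)$ is a $t$-link of type III, and (V3) finishes the proof.

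In the critical case, the pair with index $i+k$ of the segment $(\zeta,\sigma,p)$ is $(C,t)$-marked at time $n$. So $(n,p-i-k)$ is a $t$-link of type II, unless $i+k=p$, when no link is needed. By Lemma 4.2 the last pair of this segment is $(C,t)$-marked at time $n_2=2\max(n,p-i-k)$. The first pair is $C$-close to the last, so $(n_2,p)$ is also a $t$-link. Two uses of (V3) and one of (V2) lose a factor of at most $Ct^4$, which (7.2) allows. ∎

## 8. Proof of Theorem A(1)

First let $a$ be non-periodic, and of one of two types.

- **Type P:** $a$ is an iterated preimage of a repelling or parabolic periodic point. Choose $\mu$ small compared with $\inf_{q\ge1}|f^q(a)-a|>0$.
- **Type C:** $a$ is conical, with branches $\phi_k$ on $B(f^k(a),\delta_0)$. Let $\lambda_k$ be the norm of $D\phi_k$ at the centre. Then $\lambda_k\to0$ by (D3) and (D4). Choose $\mu$ small compared with $\delta_0$.

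Fix $\varepsilon>0$, small in terms of all earlier constants. In type P we use all small scales $\ell$. In type C we use the scales $\ell=\varepsilon^2\lambda_k$, with $k$ large.

**Lemma 8.1.** *At these scales the following hold.*

1. *No iterate $f^q$, $q\ge1$, maps a disk $B(z,\varepsilon^2\ell)$ with $z\in J\cap B(a,\ell/\varepsilon)$ into $B(a,\ell/\varepsilon)$.*
2. *There is $\varepsilon_*>0$, independent of $\ell$, with the following property. For each $y\in J\cap B(a,\ell/8)\setminus\{a\}$ there is $k_y$ such that $\operatorname{diam}f^{k_y}(W)\ge\varepsilon_*$ for every domain $W\ni y$ not contained in $B(a,\ell/4)$.*

*Proof.* In type C, part 2 holds with $k_y=k$, by Koebe's theorem. If part 1 fails, apply $f^k$. Then $f^q$ maps a disk of radius $\varepsilon^4/C$ centred in $J$ into a set of diameter at most $C\varepsilon$. By (D4), $q$ is bounded in terms of $\varepsilon$. If this happened for arbitrarily large $k$, then $a$ would be periodic.

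In type P, a fixed iterate sends $a$ to a periodic point $b$. The image of the disk in part 1 contains a disk $B(y',\theta|y'-b|)$, where $y'\in J\setminus\{b\}$ is near $b$ and $\theta=\theta(\varepsilon)>0$. Use a linearizing coordinate, or a repelling Fatou coordinate; in the latter, $J$ lies in a horizontal strip. The orbit of $y'$ stays near the cycle, and so away from $a$, until a subdisk about $y'$ has been mapped univalently over a disk of definite size. From then on (D4) applies. This proves part 1.

For part 2, the image of $W$ contains a path leaving such a disk about the image of $y$. The same iterate enlarges this path to a definite size. ∎

By part 1, **no obstructing $K$-cycle has size in $[\varepsilon\ell,K\ell]$**. Indeed, for a cycle of size $\rho$, the map $f^p$ sends a disk of radius $\rho/C$ to within $C\ell$ of $a$. The disk is centred at $z_{3p}$ for a univalent cycle and at $f^i(\zeta)$ for a critical one.

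**Lemma 8.2.** *If $s$ is obstructed by a univalent $K$-cycle of size at most $K\ell$, then it is obstructed by a reduced one of size less than $\varepsilon\ell$.*

*Proof.* Take such a cycle with the least period. Increasing $\rho$ preserves all the conditions, so we may assume (R1). The size cannot cross $[\varepsilon\ell,K\ell]$, so it stays below $\varepsilon\ell$.

If (R2) fails, Koebe's theorem shows that the last $4q$ steps, with the same $\rho$, form an obstructing cycle of period $q<p$. This contradicts minimality.

If (R3) fails, the exit does not occur by time $4p$. Put $w_j=|z_{j+q}-z_j|$. By Lemma 6.2, the last $4q$ steps, with radius $\max(\rho,w_{4p})$, form an obstructing cycle of period $q$. This contradicts minimality if $w_{4p}\le K\ell$. So suppose $w_{4p}>K\ell$. Note that $z_{3p},z_{4p}\in B(a,3\ell)$.

In type P we get $|f^q(a)-a|\le2w_{4p}\le C\mu^3$, contrary to the choice of $\mu$.

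In type C, first note that $p\ge k$. Otherwise $f^p$ has bounded distortion on $B(a,\ell/\varepsilon)$ and $|Df^p(z_{3p})|\le K$, contrary to Lemma 8.1(1). So the exit does not occur during $[3p,3p+k]$.

Now $w_{3p+k}\le C\mu^3\ll\delta_0$, and at each of these times $j$ the map $f$ is injective on $B(z_j,w_j/(C\mu^3))$. Lift the geodesic from $z_{3p+k}$ to $z_{3p+k+q}$ step by step along $\phi_k$. By Koebe's theorem, each lift has diameter comparable to the distance between its ends. So, inductively, the lift starting at $z_j$ ends at $z_{j+q}$. Thus
$$\ell\le w_{3p}\asymp\lambda_kw_{3p+k}.$$
It follows that $w_{3p+k}\ge\varepsilon^2/C$. So $f^q$ is regular on a disk of definite size centred in $J$, and $q$ is bounded by (D4). But $w_{3p}\le C\lambda_k\to0$. For large $k$ this contradicts the non-periodicity of $a$. ∎

### Most radii are unobstructed

Consider the critical cycles and the reduced univalent cycles that obstruct some radius with size at most $K\ell$. Let $\eta_\nu\ell$ be the supremum of their sizes when $\lg p=\nu$. By Proposition 7.1 and (V1), $\sum_\nu\sqrt{\eta_\nu}\le C$. Since $\eta_\nu\le\varepsilon$,
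$$\sum_\nu\eta_\nu\le C\sqrt\varepsilon. \tag{8.1}$$
We claim that the radii obstructed by these cycles with $\lg p=\nu$ are covered by boundedly many intervals of length $C\eta_\nu\ell$.

*Reduced univalent cycles.* By (7.1) and Lemma 4.4, the initial pair is $(C,1)$-marked at time $2p$. By Lemma 4.3, among sufficiently many such cycles, two have closely matching pairs in their first periods. Say they obstruct $s>s'$.

The first cycle then follows the second until the end of the second's first period. So it has a pair that is $C$-close to the last pair of the second. By (3.2), $s-s'\le C\eta_\nu\ell$. Hence a set of obstructed radii that are pairwise farther apart than this has bounded cardinality.

*Critical cycles.* By (3.1), two cycles with the same $(c,p)$ have comparable radii $\rho_k$. By (3.2), the radii they obstruct differ by at most $C\eta_\nu\ell$. It remains to bound, for each $c$, the number of periods with $\lg p=\nu$.

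By (3.1), the initial pair of $(\zeta,\sigma,p)$ is $(C,1)$-marked at time $p$. If there were many periods, Lemma 4.3 would give many of these segments with closely matching pairs. As in Lemma 5.1, their remaining times take boundedly many values. So many have the same remaining time, and hence comparable $\sigma$. Their points $\zeta$ all lie in $B(c,C\sigma)$, so many lie within $\sigma/C$ of one another. These points reach $c$ at different times $p$, which contradicts (D1).

This proves the claim. By (8.1) and Lemma 8.2, the obstructed radii have outer measure at most $C\sqrt\varepsilon\,\ell<\ell$. So Proposition 3.2 applies at all our sufficiently small scales:
$$\sup\{\operatorname{diam}W:\ W\text{ a pullback of }B(a,\ell/4)\}\longrightarrow0\quad\text{as }\ell\to0. \tag{8.2}$$

### Shrinking

Fix one of our scales $\ell_0$, so small that all pullbacks of $U=B(a,\ell_0/4)$ have diameter less than $\varepsilon_*$. Require also that each critical orbit not accumulating at $a$ visits $U$ at most once.

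Given $\varepsilon'>0$, choose a scale $\ell$ at which the supremum in (8.2) is less than $\varepsilon'$. For each critical point $c$ with $a\in\omega(c)$, pick $y_c=f^{m_c}(c)\in B(a,\ell/8)\setminus\{a\}$.

Consider successive pullbacks $U=U_0,U_1,\dots,U_n$. Suppose $U_j$ contains such a $c$, with $j\ge m_c+k_{y_c}$. Then $U_{j-m_c}$ contains $y_c$, and its image under $f^{k_{y_c}}$ is a pullback of $U$. By Lemma 8.1(2), $U_{j-m_c}\subset B(a,\ell/4)$. Hence $\operatorname{diam}U_n<\varepsilon'$.

If there is no such $j$, the degree of $f^n:U_n\to U$ is bounded independently of $n$. By (D5), the pullbacks of $B(a,\ell_0/8)$ in $U_n$ then have diameter less than $\varepsilon'$ for large $n$. So $a$ is shrinking.

Note the following consequence of the definition:

**(S)** Sufficiently small connected sets near a shrinking point have uniformly small pullbacks of all orders.

Finally, a periodic conical point $b$ is repelling. Successive pullbacks of a small linearizing disk about $b$ follow the cycle, shrinking geometrically, until they land near a non-periodic preimage of the cycle. These finitely many preimages are shrinking. With (S), this shows that $b$ is shrinking. ∎

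## 9. Proofs of Theorem A(2) and Theorem B

**Proof of Theorem A(2).** Let $a\in J$ be neither a parabolic periodic point nor in $\omega(c)$ for any critical point $c\in\mathcal N$. We show that $a$ is shrinking.

Let $O$ be a small compact neighbourhood of the shrinking critical points, on which shrinking and (S) hold uniformly. Fix a small $\varepsilon>0$. Take $D=B(a,s)$ very small, so that each of the other critical orbits visits it at most once. In the notation of Proposition 3.2, we claim that $\operatorname{diam}W_k(1/4)<\varepsilon$ for every chain. We use induction on $k$.

Let $j$ be the first index at which $W_j(1/2)$ has a hit by a shrinking critical point. If there is none, the degree is bounded and Lemma 3.1 applies.

Otherwise the degree is bounded up to order $j$. So $W_{j-1}(1/2)$ is covered by boundedly many sets $W^\zeta_{j-1}(1/4)$, and has diameter at most $C\varepsilon$ by induction. Thus $W_j(1/2)\subset O$. By Lemma 3.1, $W_j(1/4)$ is as small as we wish. Then (S) proves the claim.

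Now take chains starting at $a$. If $j$ is large, or if $j$ does not exist and $k$ is large, then $W_k(1/4)$ is small by (D5) and (S). If $j$ is bounded and $k$ is large, it is small by the choice of $O$. So $a$ is shrinking.

Thus every non-parabolic $a\in\mathcal N$ lies in $\omega(c_1)$ for a critical point $c_1\in\mathcal N$. Likewise $c_1\in\omega(c_2)$, and so on. Some $c_i$ repeats. It is recurrent, and $a\in\omega(c_i)$. Conversely, $\omega(c)\subset\mathcal N$ whenever $c\in\mathcal N$.

A shrinking periodic point is repelling: by (S), the iterates of the local inverse branch are defined on a fixed disk, and they converge to a constant. So parabolic and Cremer points lie in $\mathcal N$.

It remains to prove disjointness. A recurrent critical point $c\in J$ cannot land on a parabolic cycle. Near such a cycle, $J$ lies in the repelling petals. So if $\omega(c)$ contained the cycle, it would also contain a non-periodic preimage of the cycle. That point is shrinking, so $c\notin\mathcal N$. ∎

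**Proof of Theorem B.** A small disk in a rotation domain has pullbacks that do not shrink. So the boundary of the domain lies in $\mathcal N$. It has no isolated points, whereas parabolic points are isolated in $\mathcal N$ by Theorem A(2). Hence the boundary lies in $\bigcup\omega(c)$, as do all Cremer points. This set contains no repelling or parabolic periodic point. That proves (3) and the first assertion of (1).

Repelling periodic points are dense in $J$, so $\mathcal N$ is nowhere dense in $J$.

An ergodic invariant measure of positive entropy has positive Lyapunov exponent, and then almost every point is conical [PU, Chapter 11]. By Theorem A(1), no such measure is carried by $\mathcal N$. By the variational principle, $f|_{\mathcal N}$ has zero topological entropy. This proves (1).

For (2), it remains to exclude a Cremer point on the boundary of a Siegel disk $\Delta$ of a polynomial. This step is classical. Pass to an iterate that fixes both. If $J$ is disconnected, straighten a polynomial-like restriction around the component of the filled Julia set containing $\overline\Delta$ [DH]. So we may assume that $J$ is connected.

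By the Goldberg–Milnor separation theorem [GM], the fixed external rays and their landing points cut the plane into open regions, each containing at most one fixed point. No fixed ray lands at an irrationally indifferent point. So $\Delta$ and the Cremer point lie in different regions, and the Cremer point is not on $\partial\Delta$. ∎
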